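\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\a{\mathfrak{a}}
\def\b{\mathfrak{b}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\supp{\mathrm{supp}\,}

\begin{document}

\title[Isometric bendings of great spheres]{Flat maps, linear systems,
and isometric bendings of $S^n$ in $S^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isometric immersion of the unit sphere $S^n$ into the unit sphere $S^{n+p}$
must be totally geodesic if $p<n$, and need not be if $p>n$. The borderline
case $p=n$ was decided by Ferus and Pinkall for $n=2$. We decide it in all
dimensions: the great sphere $S^n\subset S^{2n}$ can be bent through smooth
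isometric embeddings that are not totally geodesic. The proof couples
copies of a single two-dimensional solution, which is built with the help of a
linear system attached to abelian subspaces of a nilpotent Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\noindent Let $S^m$ denote the unit sphere in $\R^{m+1}$. A classical question
about space forms asks for which $p$ every isometric immersion
$S^n\to S^{n+p}$ is totally geodesic. After earlier work of O'Neill and Stiel
\cite{OS}, Ferus \cite{Fe} proved that this is so for $p<n$. It is false for
$p=n+1$, as one sees by rolling $\R^{n+1}\supset S^n$ onto a Clifford torus in
$S^{2n+1}$. In the remaining case $p=n$, Ferus and Pinkall \cite{FP} found an
isometric immersion $S^2\to S^4$ that is not totally geodesic. As far as we
know, the case $p=n$ has remained open for every $n\geq 3$; see \cite{Bo, DT}
for accounts of the subject. The problem has $n(n+1)/2$ equations for $2n$
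unknown functions, so it is underdetermined for $n=2$ but overdetermined as
soon as $n\geq 4$.

\vskip0.2cm

We answer the question in every dimension.

\begin{thm}\label{main}
For every $n\geq 2$ there is a smooth family of $C^\infty$ isometric embeddings
$f_\theta : S^n\to S^{2n}$, $|\theta|<\theta_0$, such that $f_0$ is the standard
inclusion and $f_\theta$ is not totally geodesic for $\theta\neq 0$.
\end{thm}

Together with \cite{Fe}, this shows that all smooth isometric immersions
$S^n\to S^{n+p}$ are totally geodesic if and only if $p<n$. For $p=n$,
rigidity fails even among embeddings arbitrarily close to the inclusion.

\vskip0.2cm

Our linear system has an analogue in the scheme of Musso and Nicolodi \cite{MN}, in which the
Gauss--Codazzi equations of a class of submanifolds are replaced by a Pfaffian
system determined by linear data in a Lie algebra. Their model is the Cartan
tableau. There the tangent spaces are normalized to an abelian subspace, and
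what remains is the $G/G_0$-system of Terng \cite{Te}, a first order system with
freely prescribable data. Here the abelian subspaces lie in a two-step nilpotent Lie
algebra. In dimension two the resulting system is linear, and we use its free
functions to switch off one family of characteristics along a curve. We do not
use the involutivity theorem of \cite{MN}, because the solutions we need are
not analytic.

\vskip0.2cm

The geometric plan is to crease $S^n$ along its $n+1$ coordinate
hyperspheres and to smooth the creases. Creases that cross need orthogonal
normal directions, so a direct attempt uses $n+1$ of them. However, at most $n$
creases pass through any point. We construct a two-dimensional block that
allows a crease to hand over a spare normal direction to the next one, and a
chain of such blocks saves one dimension. The width of each crease is supplied
by the heights of the others, through a fixed point equation.

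Some ingredients are classical. The diagonalization of flat bilinear forms is
due to Cartan (cf. \cite{DT}). Proposition \ref{bending} is a form of the
correspondence between infinitesimal bendings and pairs of isometric
immersions. The elimination in Section \ref{s:proof} is of the same algebraic
type as the vectorial Ribaucour transformation \cite{DFT}.

\vskip0.2cm

Section \ref{s:flat} reduces the theorem to the existence of a nonlinear flat
map and studies the linear system. Section \ref{s:block} constructs the
two-dimensional block. Section \ref{s:proof} couples the blocks and proves
Theorem \ref{main}.

\vskip0.2cm

Throughout, \emph{homogeneous} means positively homogeneous of degree one, and
cones do not contain the origin. A smooth homogeneous map on
$\R^m\setminus\{0\}$ is extended by zero to a Lipschitz map on $\R^m$. Products
of differentials without a wedge are symmetric products.

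\section{Flat maps and their linear system}\label{s:flat}

\subsection{Basic definitions}

Let $\f$ be a smooth homogeneous $\R^p$-valued map on an open cone in $\R^m$.
We write $X$ for the position vector, $G=D\f$ for the Jacobian matrix, and $H$
for the Hessian. By Euler's identity, $\f=GX$ and $(dG)X=0$.

\begin{defn}
The map $\f$ is \emph{flat} if $dG^t\wedge dG=0$, that is, if
\[
 H(X_1,X_3)\cdot H(X_2,X_4)=H(X_2,X_3)\cdot H(X_1,X_4)
\]
for all vectors $X_1,\dots,X_4$. A \emph{potential} of $\f$ is a smooth
homogeneous $\R^m$-valued map $V$ such that
\begin{equation}\label{potential}
 |d\f|^2=2\,dX\cdot dV .
\end{equation}
\end{defn}

Flatness means that the image of $dG$ at each point is an abelian subspace of
the two-step nilpotent Lie algebra $\mathrm{Hom}(\R^m,\R^p)\oplus\Lambda^2\R^m$
with bracket $[G_1,G_2]=G_1^tG_2-G_2^tG_1$. It is the integrability condition
of the Pfaffian equation in the next lemma.

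\begin{lemma}\label{l:potential}
If $\f$ is flat on a simply connected cone, there is a matrix function
$\Omega$, constant on rays, with
\[
 d\Omega=G^t dG,\qquad \Omega+\Omega^t=G^tG .
\]
It is unique up to a constant skew matrix, and $V=\Omega X$ is a potential of $\f$.
\end{lemma}

\begin{proof}
The form $G^tdG$ is closed and vanishes along rays. For any primitive
$\Omega$, the symmetric matrix $\Omega+\Omega^t-G^tG$ is constant, so it can be
made zero. Since $(dG)X=0$, we have $dV=\Omega\,dX$, which gives
\eqref{potential}.
\end{proof}

\begin{prop}\label{bending}
Suppose that a smooth homogeneous map $\f:\R^{n+1}\setminus\{0\}\to\R^n$ has a
potential and is not linear. Then the conclusion of Theorem \ref{main} holds.
\end{prop}

\begin{proof}
As $V$ is Lipschitz, the maps $P_\pm=X\pm\frac12\theta^2V$ are homogeneous
diffeomorphisms of $\R^{n+1}\setminus\{0\}$ for small $\theta$. By
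\eqref{potential},
\[
 |dP_+|^2=|dP_-|^2+\theta^2|d\f|^2 .
\]
Hence $F_\theta=(P_-,\theta\f)\circ P_+^{-1}$ is an injective isometric immersion
of $\R^{n+1}\setminus\{0\}$ into $\R^{2n+1}$. Being homogeneous, it preserves
norms. It therefore restricts to an isometric embedding
$f_\theta:S^n\to S^{2n}$, and $f_0$ is the inclusion. If $f_\theta$ is totally
geodesic, then $F_\theta$ is linear, so the image of $(P_+,P_-,\theta\f)$ is a
linear subspace. Since $P_++P_-=2X$, this forces $\theta\f$ to be linear, and
hence $\theta=0$.
\end{proof}

\subsection{The linear system}

For the rest of this section, $m=3$ and $p=2$. We work in the affine plane of
points $X=(x,t,1)$. A map defined there is called flat if its homogeneous
extension is flat, that is, if $\f_{xx}\cdot\f_{tt}=|\f_{xt}|^2$. A covector
$\alpha$ on $\R^3$ defines the line $\alpha\cdot X=0$. Let $J$ be the rotation
of $\R^2$ by $\pi/2$, and put $\xi=(\cos\psi,\sin\psi)$.

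The matrices $\xi\otimes\alpha$ and $J\xi\otimes\beta$ span an abelian subspace.
Accordingly, we look for $G(u,v)$ with
\begin{equation}\label{dG}
 dG=\chi(u)\,\xi\otimes\alpha\,du+\kappa(v)\,J\xi\otimes\beta\,dv .
\end{equation}
The scalar factors $\chi$ and $\kappa$ are allowed to vanish. The right-hand
side is closed provided that, for some functions $p$ and $q$,
\begin{equation}\label{system}
 d\psi=\chi p\,du+\kappa q\,dv,\qquad
 \alpha_v=-\kappa p\,\beta,\qquad \beta_u=\chi q\,\alpha .
\end{equation}

\begin{defn}
A solution of \eqref{system} on a rectangle is \emph{regular} if the lines
$\alpha(u,v)$ and $\beta(u,v)$ meet in a single point $X(u,v)$ of the affine
plane, and $(u,v)\mapsto X(u,v)$ is an embedding.
\end{defn}

For a regular solution, $\alpha\cdot X_v=\beta\cdot X_u=0$. Moreover
$(dG)X=0$ and $dG^t\wedge dG=0$. So $\f=GX$ is a flat map on the image of $X$,
with Jacobian $G$.

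\begin{lemma}\label{l:cut}
Let $I$ be a compact interval containing $0$. Consider a regular solution near
$\{0\}\times I$ with $\chi=1$ and $\alpha\cdot X_u>0$. For each small $\delta>0$
there is a regular solution on $[-\delta,2\delta]\times I$, marked by tildes
and having the same $\kappa$, such that:
\begin{enumerate}
\item it agrees with the given one for $u\leq 0$, and $\tilde\chi=0$ for $u\geq\delta$;
\item $\tilde\psi(u,v)=\psi(h(u),v)$ with $|h|\leq\delta$, and
$\tilde G(u,v)=G(0,v)+O(\delta)$;
\item $\tilde X$ maps $\{u>0\}$ to the side $u>0$ of the curve $X(0,\cdot)$;
\item $\tilde X(\delta,\cdot)\to X(0,\cdot)$ and
$\tilde\beta(\delta,\cdot)\to\beta(0,\cdot)$ in $C^1(I)$ as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth $h$ with $h(u)=u$ for $u\leq0$, $0\leq h'\leq1$, and $h'=0$ for
$u\geq\delta$. A bar will denote evaluation at $(h(u),v)$. Let $\ell$ be the
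covector with $\ell\cdot X=-1$ on the affine plane. Put $\tilde\chi=h'$,
$(\tilde\psi,\tilde p,\tilde q)=(\bar\psi,\bar p,\bar q)$, and
\[
 \tilde\alpha=\bar\alpha+(u-h)\ell+\alpha^*,\qquad \tilde\beta=\bar\beta+\beta^* .
\]
Then \eqref{system} holds if $\alpha^*,\beta^*$ solve the linear Volterra system
\[
 \alpha^*=-\int_0^v\kappa\bar p\,\beta^*\,dv,\qquad
 \beta^*=\int_0^u h'\bar q\,\big((u-h)\ell+\alpha^*\big)\,du .
\]
Successive approximation gives a unique smooth solution. It vanishes for
$u\leq0$ and is $O(\delta^2)$. Differentiating the two equations shows that its
first derivatives are $O(\delta)$.

Thus $\tilde\alpha,\tilde\beta$ and their $v$-derivatives differ by $O(\delta)$
from those of $\alpha,\beta$ at $(0,v)$. The same is then true of $\tilde X$ and
$\tilde X_v$. Furthermore $\tilde\beta\cdot\tilde X_u=0$, and
\[
 \tilde\alpha\cdot\tilde X_u=-\tilde\alpha_u\cdot\tilde X
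 =h'\,(\alpha\cdot X_u)(0,v)+(1-h')+O(\delta).
\]
So, in the coordinates $(u,v)$ of the given solution, the Jacobian matrix of
$\tilde X$ is $\mathrm{diag}(\varrho,1)+O(\delta)$, where $\varrho$ lies between
two positive constants independent of $\delta$. Its symmetric part is positive
definite and the domain is convex. Hence $\tilde X$ is an embedding and (3)
holds. The other assertions follow from the construction.
\end{proof}

\subsection{Developable maps}

Where $\chi=0$, the quantities $G,\Omega,\psi,\beta$ depend only on $v$, and
$\f$ is affine along the lines $\beta(v)$. The direction $\xi$ is then unused,
and it can carry an additional variable.

\begin{lemma}\label{l:ribbon}
Let $G,\Omega,\psi,\beta,\kappa,q$ be smooth functions of $v$ with
\[
 G'=\kappa\,J\xi\otimes\beta,\quad \psi'=\kappa q,\quad
 \Omega'=G^tG',\quad \Omega+\Omega^t=G^tG .
\]
Let $v=v(X,r)$ be a smooth solution of $\beta(v)\cdot X+q(v)\,r=0$. Then
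\[
 \hat\f=GX+r\xi,\qquad \hat V=\Omega X+r\,G^t\xi
\]
satisfy $|d\hat\f|^2=dr^2+2\,dX\cdot d\hat V$.
\end{lemma}

\begin{proof}
We have $G'X+r\xi'=\kappa(\beta\cdot X+qr)J\xi=0$ and $(G')^t\xi=0$. Hence
$d\hat\f=G\,dX+\xi\,dr$ and $d\hat V=\Omega\,dX+G^t\xi\,dr$, and the identity
follows.
\end{proof}

\section{A two-dimensional block}\label{s:block}

On $\R^4$ we use coordinates $(x,a,b,r)$ and put $N=|x|+|a|+|b|$. For $\eta>0$, let
\begin{align*}
 D_0&=\{r=0,\ a>-\eta N,\ b>-\eta N\},\\
 D_1&=\{|r|<\eta N,\ |a|<\eta N,\ b>-\eta N\}.
\end{align*}
This section proves the following statement.

\begin{prop}\label{block}
There are $\eta>0$ and a smooth homogeneous map
$\Phi=(y,s,Q,A,B):\R^4\setminus\{0\}\to\R^5$ such that:
\begin{enumerate}
\item on the hypersurface $D_0$ and on the open set $D_1$,
\begin{equation}\label{blockid}
 dy^2+ds^2=dr^2+2\,(dx\,dQ+da\,dA+db\,dB);
\end{equation}
\item $s=0$ at all points of $D_0\cup D_1$ where $b<\eta N$;
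\item $\Phi$ is linear near each of the points $(\pm1,0,0,0)$, and
$y(x,0,0,0)=|x|$.
\end{enumerate}
\end{prop}

We first construct a flat map on a bounded region of the plane. We then cut it
off along an arch, and continue it outside the arch as a developable map.

\subsection{A local solution}

Use the coordinates $(x,\tau)$, where $\tau=t-x^2/2$. The coordinate fields are
$Y=(1,x)$ and $Z=(0,1)$. With derivatives taken in these coordinates,
\[
 H(Y,Y)=\f_{xx}-\f_\tau,\qquad H(Y,Z)=\f_{x\tau},\qquad H(Z,Z)=\f_{\tau\tau}.
\]
Let $\rho$ be a smooth nondecreasing function with $\rho(\tau)=0$ exactly for
$\tau\leq0$, and $\rho(\tau)=1$ for $\tau\geq1$. Set
\[
 U_0(\tau)=\int_0^\tau(3-\tau')\rho(\tau')\,d\tau',\quad
 U=U_0(\tau)+\tfrac12\rho(\tau-1)(1-x^2),\quad w=\int_0^\tau U\,d\tau' .
\]
For $\tau\geq2$ we have $U_x=-x$ and $U_\tau=3-\tau$.

\begin{lemma}\label{l:local}
For small $\e>0$ there is a smooth flat map $\f=(-\tau+z,\ \e w)$ on
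$\{|x|\leq2,\ \tau\leq5\}$, even in $x$, with $z=O(\e^2)$ in every $C^k$ norm.
For $\tau\leq1$ it depends only on $\tau$, and
\begin{equation}\label{explicit}
 \f_\tau=-(\cos\psi,\sin\psi),\qquad \psi=-\arcsin(\e U_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $W=w_{x\tau}^2-w_{\tau\tau}(w_{xx}-w_\tau)$. This is a polynomial in $x$,
with coefficients that are smooth in $\tau$ and vanish for $\tau\leq0$.
Flatness means
\begin{equation}\label{MA}
 z_{\tau\tau}=\frac{z_{x\tau}^2+\e^2W}{1+z_{xx}-z_\tau},
\end{equation}
and we take $z=0$ for $\tau\leq0$.

We use the Cauchy--Kowalevski theorem with continuous dependence on time
\cite{Na, Ni}, in the following form. Let $F_1,F_2$ be continuous functions of
$(x,\varsigma,\zeta)$, bounded by a constant $C$, and holomorphic in $(x,\zeta)$
for $|x|<4$, $|\zeta_i|<1/3$. Then the problem
\[
 \zeta_\varsigma=\partial_x\big[F_1(x,\varsigma,\zeta)\big]+F_2(x,\varsigma,\zeta),
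 \qquad \zeta(x,0)=0,
\]
has a unique solution, holomorphic in $|x|<3$ and with $|\zeta_i|\leq1/4$, on an
interval $0\leq\varsigma\leq\varsigma_0$ that depends only on $C$.

Put $\varsigma=\e\tau$ and $\zeta=(z_{xx},z_{x\varsigma},z_\varsigma)$. Then
\eqref{MA} becomes
\[
 \zeta_\varsigma=(\partial_x\zeta_2,\ \partial_xF,\ F),\qquad
 F=\frac{\zeta_2^2+W(x,\varsigma/\e)}{1+\zeta_1-\e\zeta_3}.
\]
If we freeze $W$ for $\tau\geq5$, then $F$ is bounded uniformly in $\e\leq1$.
So for $5\e\leq\varsigma_0$ the solution exists on $0\leq\tau\leq5$, and
$z_{\tau\tau}=\e^2F=O(\e^2)$ on the complex disc $|x|<3$. Integration in $\tau$,
Cauchy's estimates, and differentiation of \eqref{MA} show that $z$ is smooth
and is $O(\e^2)$ in every $C^k$ norm for $|x|\leq2$.

Evenness follows from uniqueness. So does \eqref{explicit}, since a map that
depends only on $\tau$ and has $|\f_\tau|=1$ is flat.
\end{proof}

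\subsection{An arch with non-focusing transversals}

\begin{lemma}\label{l:arch}
For small $\e$ there is a smooth embedded arc $\Gamma$, symmetric in $x$, with
the following properties.
\begin{enumerate}
\item It begins and ends with the segments $x=\pm1$, $-2\leq\tau\leq1$. As
$\e\to0$, it converges in $C^1$ to the union of the segments $x=\pm1$,
$-2\leq\tau\leq3$ and the semicircle $x^2+(\tau-3)^2=1$, $\tau\geq3$.
\item Near $\Gamma$ there are smooth transversal line fields $\a,\b$ with
$H(\a,\b)=0$, and $\Gamma$ is tangent to $\a$. For $\tau\leq1$ they are spanned
by $Z$ and $Y$, respectively. For $\tau>0$ the values of $H$ span $\R^2$.
\item Parametrize $\Gamma$ as $(x(v),t(v))$, starting from the end $x=1$. Then
$\b$ is spanned along $\Gamma$ by a vector $(\mu(v),1)$, and
\begin{equation}\label{nofocus}
 \mu t'-x'-\nu\mu'>0\qquad\text{for all }\ 0\leq\nu\leq10 .
\end{equation}
\end{enumerate}
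\end{lemma}

\begin{proof}
Write $H(Y,Y)=PT$, with $P>0$ and $|T|=1$. Choose $\lambda$ so that
$Z'=Z-\lambda Y$ satisfies $H(Y,Z')\perp T$. By flatness,
\[
 H(Y,Z')=k\,JT,\qquad H(Z',Z')=\frac{k^2}{P}\,T+e\,JT
\]
for some functions $k,e$. By Lemma \ref{l:local}, with all derivatives,
\[
 P=1+O(\e^2),\quad \lambda=O(\e^2),\quad k=\e U_x+O(\e^3),\quad e=\e U_\tau+O(\e^3).
\]
Where $(k,e)\neq0$, the values of $H$ span $\R^2$, and the equation
\begin{equation}\label{directions}
 k\,c_1^2+e\,c_1c_2-\frac{k^3}{P^2}\,c_2^2=0
\end{equation}
defines two distinct smooth line fields $\R(c_1Y+c_2Z')$. Substitution shows
that they are conjugate for $H$. For $0<\tau\leq1$ we have $k=\lambda=0$ and
$e\neq0$, so they are spanned by $Z$ and $Y$. We keep these two fields for
$\tau\leq0$. On compact sets where $U_\tau\neq0$, the two fields converge
smoothly, as $\e\to0$, to $\R Z$ and to the tangent field of the level curves of $U$.

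We follow the leaf of $\a$ that starts as the segment $x=1$, through three zones.

\vskip0.2cm

\emph{The zone $\tau\leq11/4$.} For $\tau\leq1$, the leaf is vertical and
$\mu=1$. For $1\leq\tau\leq11/4$ we have $U_\tau=3-\tau>0$ on $x=1$. So the leaf
converges smoothly to $x=1$, and $\mu$ converges smoothly to
\[
 \Big(1+\frac{\rho(\tau-1)}{3-\tau}\Big)^{-1}.
\]
This function is positive and nonincreasing, so \eqref{nofocus} holds for small $\e$.

\vskip0.2cm

\emph{The zone $|\tau-3|\leq1/4$.} For $|x-1|\leq1/10$, put
\[
 \omega=-\frac ek=\frac{3-\tau}{x}+O(\e^2),\qquad
 g=\frac{|k|}{P}=\e\big(x+O(\e^2)\big),\qquad S=\sqrt{\omega^2+4g^2}\geq\e .
\]
By \eqref{directions}, the fields $\a$ and $\b$ are spanned by $Z'+m_-Y$ and
$Z'+m_+Y$, where
\[
 m_\pm=\tfrac12(\omega\pm S),\qquad m_+m_-=-g^2 .
\]
Parametrized by $\tau$, the leaf satisfies $x'=m_--\lambda$. The right-hand
side converges uniformly to the Lipschitz function $\min\{(3-\tau)/x,\,0\}$. So
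the leaf converges in $C^1$ to the curve described in (1). In particular
$|x'|\leq1/3$, which gives $\omega'<0$ along the leaf. Since $|m_-|\leq S$, we
also have $g'=\e(x'+O(\e^2))=O(\e S)$. Therefore
\[
 m_+'=\frac{m_+\omega'+2gg'}{S}\leq C\e^2 .
\]
With $m=m_+-\lambda$, we have $\mu=m/(1+xm)$ and
$-x'm^2=g^2m_++O(\e^2)=O(\e^2)$. Hence
\[
 \mu'=\frac{m'-x'm^2}{(1+xm)^2}\leq C'\e^2,\qquad
 \mu t'-x'=\frac{S}{1+xm}\geq\frac\e2 .
\]
This proves \eqref{nofocus} in this zone.

\vskip0.2cm

\emph{The zone $\tau\geq13/4$.} Here $U_\tau<0$. The field $\a$ now converges
smoothly to the tangent field of the circles $U=\mathrm{const}$, and $\b$
converges to $\R Z$. So $\mu\to0$ smoothly, while $-x'$ is bounded below by a
positive constant for the arclength parameter. Again \eqref{nofocus} holds.

The leaf reaches $x=0$ in this zone. As $\f$ is even in $x$, it continues as
its own mirror image, on which \eqref{nofocus} holds by symmetry.
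\end{proof}

\subsection{Proof of Proposition \ref{block}}

Fix $\e$ as in Lemma \ref{l:arch}. We may assume that $\Gamma$ lies in
$\{|x|<11/10,\ t<9/2\}$.

\vskip0.2cm

\emph{Step 1: the linear system along $\Gamma$.} Choose coordinates $(u,v)$ near
$\Gamma=\{0\}\times I$ with $X_v\in\a$ and $X_u\in\b$. By symmetry we may take
$u=|x|-1$ and $v=\pm\tau+\mathrm{const}$ on the two end pieces $\tau\leq1$. Let
$\alpha^0,\beta^0$ be the first two covectors of the basis dual to
$(X_u,X_v,X)$. Since $H(X,\cdot)=0$ and $H(X_u,X_v)=0$,
\[
 G_u=H(X_u,X_u)\otimes\alpha^0,\qquad G_v=H(X_v,X_v)\otimes\beta^0 .
\]
The vectors $H(X_u,X_u)$ and $H(X_v,X_v)$ are orthogonal, by flatness. Both are
nonzero where $\tau>0$, because they span $\R^2$. On the end pieces they equal
$\xi$ and $-\psi_\tau J\xi$, with $\psi$ as in \eqref{explicit}.

Let $\kappa(v)$ equal $-\psi_\tau$ on the end pieces, and be smooth and positive
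in between. Let $\xi=(\cos\psi,\sin\psi)$ be the direction of $H(X_u,X_u)$
everywhere. Then $dG$ has the form \eqref{dG} with $\chi=1$. Here $\alpha,\beta$
are nonzero multiples of $\alpha^0,\beta^0$, equal to them on the end pieces,
and $\alpha\cdot X_u>0$. Where $\kappa>0$, the identity $d(dG)=0$ gives
\eqref{system}, with $p=\psi_u$ and $q=\psi_v/\kappa$. On the whole of the end
pieces, including $\tau\leq0$, one computes directly that $\alpha^0_v=0$ and
$\beta^0_u=\mp\alpha^0$. So \eqref{system} holds there with $p=0$, $q=\mp1$. We
have obtained a regular solution near $\Gamma$.

\vskip0.2cm

\emph{Step 2: extension to a strip.} Apply Lemma \ref{l:cut} with $\delta$
small. It extends $\f$ from the inside of the arch $\Gamma$ up to, and slightly
beyond, the arch $\tilde\Gamma=\tilde X(\delta,\cdot)$. For $u\geq\delta$ the
Jacobian $\tilde G$ is constant along the lines $\tilde\beta(v)$. By Lemma
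\ref{l:cut}(4), inequality \eqref{nofocus} holds for $\tilde\Gamma$ and these lines.

Follow each line upwards from $\tilde\Gamma$ to the height $t=7$. Using the
notation of Lemma \ref{l:arch} for $\tilde\Gamma$, this gives the map
\[
 (v,t)\longmapsto\big(x(v)+(t-t(v))\mu(v),\ t\big),\qquad v\in I,\quad t(v)\leq t\leq7 .
\]
By \eqref{nofocus}, the $v$-derivative of its first component is negative. So
it is a local diffeomorphism, and it is injective on $t=7$. The two extreme
segments start near $(\pm1,-3/2)$ with directions near $(\pm1,1)$. They are
disjoint, and they meet $\tilde\Gamma$ only at their initial points. The map is
thus a local diffeomorphism of a closed disc that is injective on the boundary.
By the degree formula, it is an embedding.

Extend $\tilde G$ as a constant along these segments. It is constant near each
extreme segment, since $\kappa=0$ there. We extend it by these two constants
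$G_\pm$ beyond the extreme segments. The result is a smooth flat map on the
strip $-1<t<7$, which we write as $\f=(y,s)$. It has three properties.

\begin{itemize}
\item[(a)] $s=0$ for $t<0$. Indeed, inside $\Gamma$ we have $\tau\leq t$. Outside
$\Gamma$, points with $t<0$ only involve values of $v$ for which $\tau<0$ on
$\Gamma$. For these values $\tilde\xi=(1,0)$, so the second row of $\tilde G$
vanishes.
\item[(b)] For large $\pm x$ the Jacobian is $G_\pm$. Its second row is zero,
and $y_x=\pm1+O(\delta)$. After adding a multiple of $x$ to $y$ and rescaling
$x$, we may assume $y_x=\pm1$ there.
\item[(c)] For $5<t<7$, the map is of the form considered in Lemma
\ref{l:ribbon}, with $r=0$, between the extreme segments. There
$\beta'(v)\cdot X\neq0$. Near the ends of $I$ we have $\kappa=0$ and $\xi=(1,0)$.
\end{itemize}

\emph{Step 3: homogeneous extension.} Take linear coordinates $(x,a,b)$ on
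$\R^3$ with $a=6-t$ and $b=t+\frac12$ on the affine plane. The cone over the
strip contains all points with $a,b\geq0$, $a+b>0$. By (b), the homogeneous
extension of $\f$ continues linearly to the two cones $\pm x>L(|a|+|b|)$, for
some large $L$. We call these cones the \emph{tips}. The union of the three
cones is simply connected. Let $(Q,A,B)=\Omega X$ be a potential on it, in the
coordinates $(x,a,b)$, and set $\Phi_0=(y,s,Q,A,B)$.

For small $\eta$, the domain of $\Phi_0$ contains $D_0$. A point of $D_0$ with
$b<\eta N$ lies in a tip or over $t<0$, so $s=0$ there. A point of $D_0$ with
$|a|<\eta N$ lies in a tip or over $5<t<7$.

By (c) and the implicit function theorem, Lemma \ref{l:ribbon} extends $\Phi_0$
to small values of $r/N$ over $5<t<7$. Where $G=G_\pm$ near and beyond the
extreme segments, and on the tips, we use the same formulas with constant $G$,
$\Omega$ and $\xi=(1,0)$. They are then linear and give $s=0$. By compactness,
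for small $\eta$ we obtain a smooth homogeneous map $\Phi_1$ on $D_1$ that
satisfies \eqref{blockid} and equals $\Phi_0$ for $r=0$. A point of $D_1$ with
$b<\eta N$ lies over a tip, so $s=0$ there as well.

Finally, halve $\eta$ and put $\Phi=\chi_0\Phi_0+\chi_1(\Phi_1-\Phi_0)$. Here
$\Phi_0$ is regarded as independent of $r$. The functions $\chi_i$ are smooth
cut-offs, constant on rays and supported in the domains of $\Phi_i$, with
$\chi_0=1$ on $D_0\cup D_1$ and $\chi_1=1$ on $D_1$. This map has all the
required properties. \qed

\section{Coupling the blocks}\label{s:proof}

\subsection{The first crease}

The chain of blocks begins with a simpler one.

\begin{lemma}\label{l:first}
There is a smooth homogeneous map $\Psi=(s,Q,B)$ of $(x,b)\in\R^2\setminus\{0\}$
such that, on the cone $b>-|x|/2$,
\[
 ds^2=2\,(dx\,dQ+db\,dB),\qquad s=0\ \text{ where }\ b<|x|,\qquad B(x,0)=-|x| .
\]
It is linear near each of the points $(\pm1,0)$.
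\end{lemma}

\begin{proof}
Let $f$ be smooth and supported in $[-1,1]$, with $\int f'^2=4$. Put
$s=bf(x/b)$ for $b>0$, and $s=0$ for $|b|<|x|$. This function is flat on the
simply connected cone $b>-|x|$, since its Hessian has rank at most one. Let
$(Q,B)=\Omega X$ be a potential. With $u=x/b$ we have $G=(f',\,f-uf')$. So the
total change of the entry $\Omega_{bx}$ across the crease is
\[
 \int(f-uf')f''\,du=-\frac12\int f'^2\,du=-2 .
\]
After adding a constant skew matrix to $\Omega$, we get $B(x,0)=-|x|$. It remains
to multiply by a cut-off equal to $1$ on $b\geq-|x|/2$.
\end{proof}

\subsection{The fixed point equation}

Let $x=(x_0,\dots,x_n)\in\R^{n+1}$, and introduce auxiliary variables
$\sigma=(a_1,\dots,a_n,b_0,\dots,b_n)\in\R^{2n+1}$. Define successively
\begin{align*}
 (s_0,Q_0,B_0)&=\Psi(x_0,b_0),\\
 (y_j,s_j,Q_j,A_j,B_j)&=\Phi(x_j,a_j,b_j,s_{j-1})\qquad(j=1,\dots,n).
\end{align*}
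Thus $y=(y_1,\dots,y_n)$ and $\Sigma=(A_1,\dots,A_n,B_0,\dots,B_n)$ are
homogeneous Lipschitz functions of $(x,\sigma)$. Let $\Lambda$ be a Lipschitz
constant, for the $\ell^1$ norm, of all components of $\Phi$ and $\Psi$.

Given constants $\lambda_0,\dots,\lambda_n\geq1$, define a linear map
$M:\R^n\to\R^{2n+1}$ and a skew-symmetric endomorphism $K$ of $\R^{2n+1}$ by
\begin{gather*}
 (My)_{a_j}=\sum_{1\leq i<j}y_i,\qquad (My)_{b_j}=\lambda_j\sum_{i>j}y_i,\\
 (K\Sigma)_{a_j}=-B_0,\qquad (K\Sigma)_{b_0}=\sum_{j=1}^nA_j,\qquad
 (K\Sigma)_{b_j}=0\quad(j\geq1).
\end{gather*}
For a small constant $c>0$, consider the equation
\begin{equation}\label{fixed}
 \sigma=c\,M\big(y-\tfrac12E\big)+c\,K\Sigma,\qquad\text{where }\ E=c\,M^t\Sigma .
\end{equation}
The $\lambda_j$ will be chosen first and $c$ last. The constants in the symbols
$O(\cdot)$ below may depend on all the $\lambda_j$.

For small $c$, the right-hand side of \eqref{fixed} is a contraction in
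$\sigma$. So there is a unique solution $\sigma(x)$, and it is homogeneous and
Lipschitz. From now on all quantities are regarded as functions of $x$. For the
estimates we normalize $\sum|x_i|=1$, and we put
\[
 L_j=\sum_{0\leq i<j}|x_i|,\qquad R_j=\sum_{i>j}|x_i|,\qquad N_j=|x_j|+|a_j|+|b_j| .
\]
Equation \eqref{fixed} gives $\sigma=O(c)$. The $s$-components of $\Psi(x,0)$ and
$\Phi(x,0,0,0)$ vanish, so $s_j=O(c)$ for all $j$. Consequently
\[
 y_j=|x_j|+O(c),\qquad B_0=-|x_0|+O(c),\qquad |A_j|\leq\Lambda|x_j|+O(c).
\]
Take $\lambda_0=\Lambda+1$. Substituting in \eqref{fixed}, we find $b_n=0$ and
\begin{gather}
 a_j=cL_j+O(c^2),\qquad b_j=c\lambda_jR_j+O(c^2)\qquad(j\geq1),\label{ab}\\
 cR_0-O(c^2)\leq b_0\leq(2\Lambda+1)c+O(c^2).\label{b0}
\end{gather}
Since $L_j+|x_j|+R_j=1$, it follows for small $c$ that
\begin{equation}\label{domain}
 b_0>-\tfrac12|x_0|,\qquad N_j\geq\tfrac12c,\qquad a_j>-\eta N_j,\qquad
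 b_j>-\eta N_j\qquad(j\geq1).
\end{equation}
In particular, no block is evaluated at the origin. By the implicit function
theorem, $\sigma$ and all the other quantities are smooth on
$\R^{n+1}\setminus\{0\}$.

\begin{lemma}\label{l:chain}
The constants $\lambda_1,\dots,\lambda_n$ can be chosen so that the following
holds for all small $c$. For each $j\geq1$, every $x\neq0$ has a neighborhood
which $(x_j,a_j,b_j,s_{j-1})$ maps into $D_0$ or into $D_1$. Moreover, $s_n=0$
identically.
\end{lemma}

\begin{proof}
Put $C_0=\Lambda(2\Lambda+2)$ and $r_0=1/2$. For $j=1,\dots,n$, choose
$\lambda_j\geq1$ with
\[
 \eta\,\lambda_j\,r_{j-1}\geq C_{j-1}+3,
\]
and then put
\[
 C_j=\Lambda(\lambda_j+3+C_{j-1}),\qquad r_j=\frac{1}{2(1+\lambda_j/\eta)} .
\]
By \eqref{ab}, \eqref{b0} and the Lipschitz bounds, $|a_j|\leq2c$ and
$|s_j|\leq C_jc$ for small $c$. We prove the first assertion by induction on
$j$, together with the statement
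\begin{equation}\label{support}
 R_j\geq r_j\quad\text{on }\ \supp s_j .
\end{equation}
On $\supp s_0$ we have $|x_0|\leq b_0=O(c)$, so \eqref{support} holds for $j=0$.

Let $j\geq1$. If $x\notin\supp s_{j-1}$, then by \eqref{domain} a neighborhood of
$x$ is mapped into $D_0$. If $x\in\supp s_{j-1}$, then for $c\lambda_j\leq1$ we have
\[
 N_j\geq|x_j|+b_j\geq c\lambda_jR_{j-1}-O(c^2)\geq c\lambda_jr_{j-1}-O(c^2).
\]
Hence $\eta N_j>(C_{j-1}+2)c$, which exceeds both $|a_j|$ and $|s_{j-1}|$. So $x$
is mapped into the open set $D_1$.

Proposition \ref{block}(2) now shows that $b_j\geq\eta N_j$ on $\supp s_j$. At
such points, \eqref{ab} gives $|x_j|=O(c)$ and $\eta L_j\leq\lambda_jR_j+O(c)$.
Therefore $1\leq(1+\lambda_j/\eta)R_j+O(c)$, which proves \eqref{support}.

Finally, $b_n=0<\eta N_n$ everywhere, so $s_n=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{l:first}, Proposition \ref{block} and Lemma \ref{l:chain}, the
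following identities hold on $\R^{n+1}\setminus\{0\}$:
\begin{align*}
 ds_0^2&=2\,(dx_0\,dQ_0+db_0\,dB_0),\\
 dy_j^2+ds_j^2-ds_{j-1}^2&=2\,(dx_j\,dQ_j+da_j\,dA_j+db_j\,dB_j)\qquad(j=1,\dots,n).
\end{align*}
Put $V=(Q_0,\dots,Q_n)$. Adding the identities and using $s_n=0$, we get
\[
 |dy|^2=2\,dx\cdot dV+2\,d\sigma\cdot d\Sigma .
\]
Since $K$ is skew-symmetric, \eqref{fixed} gives
\[
 2\,d\sigma\cdot d\Sigma=2\,dy\cdot dE-|dE|^2 .
\]
Hence the smooth homogeneous map $\f=y-E:\R^{n+1}\setminus\{0\}\to\R^n$ satisfies
\[
 |d\f|^2=2\,dx\cdot dV .
\]
On $\sum|x_i|=1$ its components are $\f_j=|x_j|+O(c)$, so it is not linear for
small $c$. Proposition \ref{bending} completes the proof. \qed

\begin{remark}
By the theorem of Ferus \cite{Fe}, the image of $f_\theta$, $\theta\neq0$, lies in
no great hypersphere of $S^{2n}$. On the other hand, where all the $|x_j|$ are
large compared with $c$, every block is linear, and $f_\theta$ is totally
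geodesic on the corresponding open set. These embeddings are therefore not real
analytic. Our argument does not decide whether analytic examples exist.
\end{remark}

\end{document}
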